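\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{rough1}{Rough Version of Embedding Theorem}
\newtheorem*{rough2}{Rough Version of Vanishing Theorem}
\theoremstyle{definition}
\newtheorem*{conventions}{Basic Conventions}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ball}{\mathsf{b}}
\newcommand{\End}{\mathcal{E}nd\,}
\newcommand{\Hom}{\mathcal{H}om}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Spec}{\operatorname{Spec}}
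\newcommand{\tr}{\operatorname{tr}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\hd}[1]{|\omega_{#1}|^{1/2}}

\begin{document}

\title[Injectivity of Orbital Integrals]{Injectivity of Orbital Integrals for the Stack of Vector Bundles over a Local Field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $C$ be a smooth projective curve of genus at least two over a non-archimedean local field. Integration along orbits takes a Schwartz half-density on the stack of vector bundles on $C$ to a half-density on the moduli space of stable bundles. We prove that this map is an embedding into $L^2$, in every rank and degree, with no hypothesis on the characteristic or on the reduction of $C$. The proof gives an explicit inversion formula. It rests on a vanishing theorem for distributions whose Fourier components lie on unstable Higgs bundles. It follows that the Schwartz space itself has a basis of eigenvectors for the Hecke operators at rational points.
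\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

\subsection{Introduction}
The analytic Langlands program attaches two function spaces to a curve $C$ over a local field $F$ \cite{BK, EFK1}. One is the Hilbert space of square-integrable half-densities on the moduli space of stable bundles. The other is the Schwartz space of half-densities on the whole moduli stack. Hecke operators act on the Schwartz space by construction, whereas spectral theory takes place in the Hilbert space. The two are linked by a map $\iota$, given by orbital integrals, which retains only the values at stable bundles.

Braverman and Kazhdan conjectured that $\iota$ lands in the Hilbert space \cite[Conjecture~3.5]{BK} and that, for non-archimedean $F$, the Schwartz space has a basis of Hecke eigenvectors \cite[\S5]{BK}. Etingof, Frenkel and Kazhdan define a Schwartz space as a subspace of the Hilbert space, and conjecture that it agrees with the Schwartz space of the stack \cite[Remark~2.19]{EFK2}. This requires $\iota$ to be injective.

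Injectivity is the analogue, for the stack of bundles, of Harish-Chandra's theorem that regular orbital integrals are dense among invariant distributions \cite{HC}. Statements of this kind can fail: they do so for $\operatorname{SL}_2$ acting on $2\times2$ matrices by left multiplication, and for some symmetric spaces \cite{RR}. The stack of bundles is non-separated, has non-reductive stabilizers and is not of finite type, and each of these features might produce a kernel. We show that for vector bundles there is none.

\begin{rough1}
Over a non-archimedean local field, a Schwartz half-density on the stack of vector bundles is determined by its orbital integrals at almost all stable bundles.
\end{rough1}

\noindent
The proof passes to the cotangent stack. At each finite level, a distribution on the stack has Fourier components indexed by Higgs bundles over the residue field.

\begin{rough2}
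If all Fourier components of a distribution at semistable Higgs bundles vanish, then the distribution vanishes at that level.
\end{rough2}

Earlier work concerns the existence and regularity of orbital integrals, or the Hilbert space itself. For rank two and fixed determinant, $\iota$ produces smooth half-densities on the very stable locus \cite{BKP1}. Square integrability for general stacks is studied in \cite{KP}, and compactness of Hecke operators for $\PGL_2$ in \cite{Comp}. As far as we know, the kernel of $\iota$ had not been determined for any rank $r\geq2$ in genus at least two.

\subsection{Precise Statement of Results}\label{sec:statements}
Let $F$ be a non-archimedean local field of any characteristic, with ring of integers $\cO$, uniformizer $t$ and residue field $k$ of order $q$. Let $C$ be a smooth, projective, geometrically connected curve over $F$ of genus $g\geq2$. Fix a rank $r$ and a degree $d$. Write $\cS$ for the Schwartz space of half-densities on the stack of vector bundles of this rank and degree (Section \ref{sec:schwartz}), and $M$ for the $F$-analytic manifold of geometrically stable ones.

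\begin{thm}\label{thm:main}\mbox{}
\begin{enumerate}
\item[(i)] The orbital integrals defining $\iota$ converge absolutely almost everywhere on $M$, and $\iota(\cS)\subseteq L^2(M)$.
\item[(ii)] The map $\iota:\cS\to L^2(M)$ is injective.
\end{enumerate}
\end{thm}

\noindent
Part (ii) is the main result, and part (i) is a step in its proof. Dually, (ii) says that the orbital integrals at the points of any full-measure subset of the locus of convergence span a weakly dense subspace of the space $\cS^*$ of all distributions.

We deduce (ii) from an explicit formula. Choose a regular projective model $\cC$ of $C$ over $\cO$, with special fiber $X$. Let $V_n$ be the space of functions on isomorphism classes of vector bundles $\cE$ on $\cC$, of rank $r$ and degree $d$, that depend only on $\cE/t^n\cE$. The finitely supported ones map to $\cS$ by a natural map $j$, and the images $\cS_n$ exhaust $\cS$. The restriction of $D\in\cS^*$ to $\cS_n$ is represented by a function $h\in V_n$. This function has a finite Fourier expansion
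\[
h(\cE)=\sum_\xi h(\cE,\xi),
\]
where $\xi$ runs over the Higgs fields on $N=\cE/t\cE$. Details are in Section \ref{sec:level}.

\begin{thm}\label{thm:vanishing}
Let $n\geq3$, and let $h\in V_n$ represent a distribution $D\in\cS^*$. If $h(\cE,\xi)=0$ whenever $(N,\xi)$ is semistable, then $h=0$.
\end{thm}

For a semistable Higgs bundle $(N,\xi)$ put
\[
\varepsilon(N,\xi)=\sum_{m\geq0}\ \sum_{0\subsetneq A^1\subsetneq\dots\subsetneq A^m\subsetneq N}\frac{(-1)^m}{m+1},
\]
where the $A^i$ are $\xi$-invariant subsheaves with the same slope as $N$. Define
\[
h^\sharp(\cE)=\sum_{\xi\ \mathrm{semistable}}\varepsilon(N,\xi)\,h(\cE,\xi).
\]
This is a finitely supported element of $V_n$.

\begin{thm}\label{thm:inversion}
Let $n\geq3$. The space $\cS_n$ is finite-dimensional. If $h\in V_n$ represents $D\in\cS^*$, then
\[
D(\varphi)=\int_M\iota(\varphi)\,\iota(jh^\sharp)\qquad\text{for all }\varphi\in\cS_n.
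\]
\end{thm}

Hecke operators change the degree. Suppose that $C$ has a rational point $x_0$, and identify the degrees $d$ and $d+r$ by twisting with $\cO_C(x_0)$. Let $\cS^{\mathrm{per}}$ be the direct sum of the Schwartz spaces over $d\in\mathbb{Z}/r$.

\begin{corollary}\label{cor:hecke}
The space $\cS^{\mathrm{per}}$ has a basis of joint eigenvectors for the Hecke operators at the points of $C(F)$, and $\iota$ carries it to an orthonormal basis of the Hilbert space.
\end{corollary}

The conjectures quoted above are formulated for semisimple groups. We treat $\GL_r$, and deduce injectivity for the $\PGL_r$-bundles that come from vector bundles (Corollary \ref{cor:pgl}). We do not treat other groups or archimedean fields. Nor do we prove the remaining part of the comparison in \cite{EFK2}, namely that every $L^2$ eigenvector lies in the image of $\iota$.

\subsection{Methods}
The integral models of a bundle form a simplicial complex resembling a Bruhat--Tits building, and an orbital integral is a sum over its vertices. We join any two vertices by a canonical path. Paths are the integral points of smooth stacks, so we can count them and apply stationary phase to them. The count shows that paths of length $\ell$ contribute at most a polynomial in $\ell$ times $q^{-(g-1)\ell}$.

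Theorem \ref{thm:vanishing} is proved by induction on the instability type, as is the vanishing theorem of \cite{MN} for $\mathcal{D}$-modules with unstable singular support. The inductive step runs Langton's algorithm \cite{Langton} on Fourier components, and the count of paths disposes of the part that never terminates. Theorem \ref{thm:inversion} then follows from a cancellation in an alternating sum over simplices. Such sums are familiar from the representation theory of $p$-adic groups \cite{SS, MS, BKV}, with the minimal $K$-types of \cite{MP} in the role of semistable Higgs fields. The weights $\varepsilon$ have the form of Joyce's logarithm \cite{Joyce}. For curves with good reduction, the spaces $V_n$, the map $j$ and the decomposition by Higgs fields appear in \cite{BKPW, BKP2}.

Section \ref{sec:prelim} collects the tools. Paths are constructed in Section \ref{sec:paths} and counted in Section \ref{sec:count}. Section \ref{sec:fourier} contains the Fourier analysis, Section \ref{sec:proofs} proves the theorems, and Section \ref{sec:applications} gives the applications.

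\section{Preliminaries}\label{sec:prelim}

\begin{conventions}
We keep the notation of Section \ref{sec:statements}. The model $\cC$ exists by \cite[Proposition~10.1.8]{Liu}. Its special fiber $X$ is a connected Gorenstein curve with $\chi(\cO_X)=1-g$, which may be reducible or non-reduced. We write $K$ for its dualizing line bundle and fix a very ample $\cO_X(1)$. We also fix a nontrivial character $\psi$ of the additive group of $k$.

We write $\cB$ for the $\cO$-stack of vector bundles on $\cC$ of rank $r$ and Euler characteristic $d+r(1-g)$. It is smooth of relative dimension $\delta=r^2(g-1)$ and has affine diagonal. The canonical bundle of $\cB_F$ is $\omega=\det R\Gamma(\End E)$. On the stable locus it is the canonical bundle of $M$.
\end{conventions}

\subsection{The Schwartz Space}\label{sec:schwartz}
Let $T\to\cB_F$ be a smooth morphism from a scheme of finite type. A \emph{test section} on $T$ is a locally constant, compactly supported section of $|\omega_T|\otimes|\omega|^{-1/2}$ on $T(F)$. The space $\cS$ is the direct limit, over open substacks $[T/\GL_m]\subseteq\cB_F$, of the $\GL_m(F)$-coinvariants of test sections on $T$. We use the following properties \cite[\S6]{GK}, \cite[\S\S2.2--2.3]{BK}. Every test section has a class in $\cS$, and these classes span $\cS$. The class is unchanged by integration along a smooth morphism $T'\to T$ over $\cB_F$.

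The stable locus in $T(F)$ is the complement of a nowhere dense Zariski closed set, so it has full measure. It maps to $M$ by a submersion. The orbital integral $\iota(\nu)$ of a test section $\nu$ is its integral along the fibers of this submersion. Where it converges it is a half-density on $M$. By Tonelli's theorem, for $\nu\geq0$ it is unchanged by integration along smooth morphisms $T'\to T$.

\subsection{Higgs Sheaves on the Special Fiber}
For a coherent sheaf $A$ on $X$ write $\chi(A(m))=\rho(A)m+\chi(A)$. If $A$ is pure of dimension one, its slope is $\mu(A)=\chi(A)/\rho(A)$. All $N\in\cB(k)$ have the same Hilbert polynomial, and we denote their slope by $\mu_0$. A subsheaf is \emph{saturated} if the quotient has no nonzero subsheaf of finite length.

A \emph{Higgs field} is a map $\xi:N\to N\otimes K$. A saturated subsheaf is $\xi$-invariant if and only if it is so at the generic points of $X$. A pure Higgs sheaf is \emph{semistable} if no invariant subsheaf has greater slope. All subsheaves are taken over $k$.

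\begin{lemma}\label{lem:finite}
Let $c$ be a real number.
\begin{enumerate}
\item Up to isomorphism, only finitely many $N\in\cB(k)$ have $\mu_{\max}(N)\leq c$.
\item A given $N$ has only finitely many subsheaves $A$ with $\chi(A)\geq c$.
\item There is a $c'$ such that $\mu_{\max}(N)\leq c'$ whenever $N\in\cB(k)$ carries a Higgs field all of whose nonzero invariant subsheaves have slope at most $c$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (1) the slopes of the pure quotients of $N$ are bounded below. By Serre duality the bundles $N$ are therefore $m$-regular for a fixed $m$, so they occur among the $k$-points of a single Quot scheme. In (2) we have $\chi(A)\leq h^0(N)$, so only finitely many Quot schemes are involved.

For (3) we follow \cite{Nitsure}. Choose a map $K\to\cO_X(\kappa)$, with $\kappa\geq0$, that is invertible at all generic points. Let $(N^i)$ be the Harder--Narasimhan filtration of $N$, with slopes $\mu_1>\mu_2>\cdots$. If $N^i$ is not invariant, there is a nonzero map $N^i\to(N/N^i)(\kappa)$, so $\mu_i\leq\mu_{i+1}+\kappa$. The first invariant $N^i$ has $\mu_i\leq c$. Hence $\mu_1\leq c+\kappa\rho(N)$.
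\end{proof}

Among the invariant subsheaves of $(N,\xi)$ of maximal slope there is a largest one, the \emph{maximal destabilizing subsheaf} $A$. It is saturated. The \emph{type} of $\xi$ is the pair $(\mu(A),\rho(A))$. We order types lexicographically. Slopes of types are at least $\mu_0$ and have bounded denominators, so this is a well-ordering. The semistable Higgs fields are those of type $(\mu_0,\rho(N))$, which precedes all other types.

Fix an unstable type $\theta=(\sigma,\rho)$. Call an ordered pair $(P,Q)$ of pure Higgs sheaves \emph{$\theta$-admissible} if $P$ is semistable with $(\mu(P),\rho(P))=\theta$ and every nonzero invariant subsheaf of $Q$ has slope less than $\sigma$. The next lemma is the basic step of \cite{Langton}.

\begin{lemma}\label{lem:langton}
Let $A$ and $B$ be proper nonzero saturated invariant subsheaves of $(N,\xi)$.
\begin{enumerate}
\item The pair $(A,N/A)$ is $\theta$-admissible if and only if $\xi$ has type $\theta$ and maximal destabilizing subsheaf $A$.
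\item If $(N/B,B)$ is $\theta$-admissible, then $\xi$ has type at most $\theta$. In case of equality, its maximal destabilizing subsheaf is a direct complement of $B$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $A'\neq0$ be invariant. If $(A,N/A)$ is admissible, filter $A'$ by $A'\cap A$. This gives $\mu(A')\leq\sigma$, with equality only if $A'\subseteq A$. The converse in (1) follows from the maximality of $A$. In (2), filtering by $A'\cap B$ gives $\mu(A')\leq\sigma$, with equality only if $A'$ embeds in $N/B$. In that case $\rho(A')\leq\rho$. If also $\rho(A')=\rho$, the Hilbert polynomials agree and the embedding is an isomorphism.
\end{proof}

\subsection{Smooth Models and Balls}\label{sec:models}
\begin{defn}
A \emph{smooth model} is a smooth algebraic stack $\cZ$ over $\cO$ with affine diagonal, together with an isomorphism $\cZ_F\cong\cB_F$, such that every $\cO$-point with stable generic fiber has automorphism group $\cO^\times$. Morphisms of smooth models are required to respect the isomorphisms with $\cB_F$.
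\end{defn}

The stack $\cB$ is an example. Let $z\in\cZ(\cO)$ have generic fiber $E$. A generator of $z^*\omega_{\cZ/\cO}$ defines a positive element $|\omega_z|$ of the fiber of $|\omega|$ at $E$. We write $\TT_z$ for the $\cO$-module of first-order deformations of $z$. Then $\TT_z/t\TT_z$ is the tangent space of $\cZ_k$ at the reduction of $z$. For $\cE\in\cB(\cO)$ we have $\TT_\cE=H^1(\cC,\End\cE)$.

A \emph{chart} at $z$ consists of a smooth morphism $T\to\cZ$ from an affine scheme, a lift of $z$ to $T(\cO)$, and $m$ \'etale coordinates centered at that lift. Charts exist by \cite[Th\'eor\`eme~6.3]{LMB} and Hensel's lemma. A chart gives a surjection $\cO^m\to\TT_z$. For $a\geq1$, the \emph{ball of level $a$} is the set of points of $T(\cO)$ congruent to the base point modulo $t^a$. These points have coordinates $t^ay$ with $y\in\cO^m$. We write $z_y$ for the corresponding point of $\cZ(\cO)$, and $dy$ for the Haar probability measure on $\cO^m$.

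For a $k$-linear functional $\eta$ on $\TT_z/t\TT_z$, define
\[
\ball_a(z,\eta)=\text{the class in $\cS$ of the test section }\ \psi(\eta(y))\,dy\otimes|\omega_{z_y}|^{-1/2}.
\]
This is independent of the chart. Indeed, two charts are dominated by their fiber product over $\cZ$, and a smooth morphism is a projection in suitable coordinates. A change of coordinates acts on the variable $y$ by an isometry of $\cO^m$ that is congruent to its linear part modulo $t$.

If $p:\cZ'\to\cZ$ is a morphism of smooth models, then
\begin{equation}\label{eq:ratio}
|\omega_{p(z)}|/|\omega_z|\quad\text{depends only on $z$ modulo $t$}.
\end{equation}
This is because, in a chart, the ratio of the two generators is a unit of $\cO[[y]][1/t]$, hence a power of $t$ times a unit of $\cO[[y]]$.

The \emph{residue class of level $a$} of $z$ is the set of isomorphism classes of $z'\in\cZ(\cO)$ that become isomorphic to $z$ modulo $t^a$. By smoothness it is the image of the ball of level $a$. Put
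\[
v_a(z)=\frac{(1-q^{-1})\,q^{-a\delta}}{\#\Aut(z\bmod t^a)}\leq1.
\]

\begin{lemma}\label{lem:mass}
Let $w$ be a function on the residue class of level $a$ of $z$ that depends only on the reduction modulo some power of $t$. The direct image on $M$ of the measure $w(z_y)\,dy$ is the density
\[
E\longmapsto v_a(z)^{-1}\sum_{z'}w(z')\,|\omega_{z'}|,
\]
where $z'$ runs over the members of the residue class with generic fiber $E$.
\end{lemma}
\begin{proof}
The fiber of the ball over $E$ is the disjoint union of the sets $\{y:z_y\cong z'\}$. The scheme $T\times_{\cZ,z'}\Spec\cO$ is smooth over $\cO$ of relative dimension $m-\delta$. Consider its $\cO$-points that lie over the base point of $T$ modulo $t^a$. By Weil's formula \cite{Weil}, their volume is $q^{-a(m-\delta)}\#\Aut(z\bmod t^a)$. They form an $\cO^\times$-torsor over $\{y:z_y\cong z'\}$, and $\cO^\times$ has volume $1-q^{-1}$. The claim follows because $\omega_T=\omega_{T/\cZ}\otimes\omega_\cZ$ and $dy=q^{am}|\omega_T|$.
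\end{proof}

\subsection{Functions of Level $n$}\label{sec:level}
A \emph{lattice} in a bundle $E$ on $C$ is a vector bundle on $\cC$ with generic fiber $E$, regarded as a subsheaf of the direct image of $E$. Reflexive sheaves on the regular surface $\cC$ are locally free. Hence lattices exist, and the intersection of two lattices is a lattice. A \emph{vertex} of $E$ is a lattice up to multiplication by powers of $t$. For $E\in M$, the vertices are the isomorphism classes in $\cB(\cO)$ with generic fiber $E$.

We identify $V_n$ with the space of functions on the set $Y_n$ of isomorphism classes in $\cB(\cO/t^n)$. The element $\ball_n(\cE,0)$ depends only on the class of $\cE$ in $Y_n$. For $f\in V_n$ with finite support in $Y_n$, put
\[
j(f)=\sum_{\cE\in Y_n}v_n(\cE)f(\cE)\,\ball_n(\cE,0),\qquad \int f=\sum_{\cE\in Y_n}v_n(\cE)f(\cE).
\]
Let $\cS_n$ be the image of $j$. A ball is a disjoint union of balls of the next level, so $\cS_n\subseteq\cS_{n+1}$. By Lemma \ref{lem:mass}, the orbital integral of the test sections defining $j(f)$ is
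\begin{equation}\label{eq:theta}
\Theta f(E)=\sum_{\cE}f(\cE)\,\hd{\cE},\qquad\text{and}\qquad \int f=\int_M\sum_\cE f(\cE)\,|\omega_\cE|.
\end{equation}
Both sums run over the vertices of $E$.

\begin{lemma}\label{lem:exhaust}
For every test section $\nu\geq0$ there are an $n$ and a finitely supported $f\geq0$ in $V_n$ such that the class of $\nu$ is $j(f)$ and $\iota(\nu)=\Theta f$. In particular, $\cS=\bigcup_n\cS_n$.
\end{lemma}
\begin{proof}
By a partition of unity we may work near a point $b\in T(F)$. Choose a lattice $\cE$ in the bundle corresponding to $b$, and a chart $T'\to\cB$ at $\cE$. The scheme $T\times_{\cB}T'_F$ is smooth over both factors and has an $F$-point $b''$ over the two base points. A test section supported close enough to $b$ is the direct image of one supported near $b''$, which we may take nonnegative. The direct image of the latter on $T'(F)$ is supported in the ball of level one. For large $n$ it is a nonnegative combination of the sections $dy\otimes|\omega_{z_y}|^{-1/2}$ on balls of level $n$.
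\end{proof}

From now on $n\geq3$. The function \emph{representing} $D\in\cS^*$ is $h(\cE)=D(\ball_n(\cE,0))$, so that
\[
D(jf)=\int fh.
\]

Let $N=\cE/t\cE$. The lifts of $\cE/t^{n-1}\cE$ to $\cO/t^n$ form a torsor under $H^1(X,\End N)$, whose action we write as $\cE\mapsto\cE+\alpha$. By Serre duality, the dual of $H^1(X,\End N)$ is the space of Higgs fields on $N$. For $f\in V_n$ define
\[
f(\cE,\xi)=\frac{1}{\#H^1(X,\End N)}\sum_\alpha f(\cE+\alpha)\,\psi(-\langle\xi,\alpha\rangle).
\]
Then
\begin{equation}\label{eq:fourier}
f(\cE)=\sum_\xi f(\cE,\xi),\qquad f(\cE+\alpha,\xi)=\psi(\langle\xi,\alpha\rangle)\,f(\cE,\xi).
\end{equation}
If $h$ represents $D$, then
\begin{equation}\label{eq:hball}
h(\cE,\xi)=D(\ball_{n-1}(\cE,-\xi)).
\end{equation}

\section{Lattices and Taut Paths}\label{sec:paths}
In this section we join two vertices by a canonical path, and we realize such paths as points of smooth models.

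\subsection{Edges}\label{sec:edges}
An \emph{edge} is a pair of lattices with $t\cE\subsetneq\cE'\subsetneq\cE$. Write $N,N'$ for their special fibers, and put
\[
A=\cE'/t\cE\subseteq N,\qquad B=t\cE/t\cE'\subseteq N'.
\]
The inclusion induces $u:N'\to N$, with kernel $B$ and image $A$. Multiplication by $t$ induces $v:N\to N'$, with kernel $A$ and image $B$. Thus $N'/B\cong A$ and $N/A\cong B$. By the depth criterion for local freeness, the edges starting at $\cE$ correspond to the proper nonzero saturated subsheaves $A\subseteq N$.

The algebra $\cA=\End\cE\cap\End\cE'$ is locally free over $\cO_\cC$. It contains $t\End\cE$ and $t\End\cE'$. Its unit group $\cA^\times$ is a smooth affine group scheme, whose torsors are the locally free right $\cA$-modules of rank one. These form an open substack of a stack affine over the stack of bundles of rank $r^2$. This open substack is smooth because $H^2$ vanishes on a curve. Its generic fiber is the stack of rank $r$ bundles on $C$, and we restrict to degree $d$.

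We obtain a smooth model, the \emph{edge stack}, with two morphisms to $\cB$ given by twisting $\cE$ and $\cE'$. Its $\cO$-points are the edges that are \'etale-locally isomorphic to the given one. We fix one such stack for each local isomorphism type. At the point $z=(\cE,\cE')$ the tangent complex is $R\Gamma(\cC,\cA)[1]$. Comparing determinants of cohomology gives
\begin{equation}\label{eq:edgeratio}
|\omega_\cE|=q^{\chi(\End\cE/\cA)}\,|\omega_z|,\qquad|\omega_{\cE'}|=q^{\chi(\End\cE'/\cA)}\,|\omega_z|.
\end{equation}

Call the edge \emph{standard} if $A$ is locally a direct summand of $N$. Since $X$ is connected, $A$ then has constant rank $s$, with $0<s<r$. Locally $\cE'\subseteq\cE$ is the inclusion $\cO_\cC^s\oplus t\cO_\cC^{r-s}\subseteq\cO_\cC^r$. A computation with block matrices shows two things. First, $\cA/t\cA$ is the full endomorphism sheaf of the diagram $(N,N',u,v)$. Second, the quotients in \eqref{eq:edgeratio} are the mutually dual bundles $\Hom(A,B)$ and $\Hom(B,A)$. By Riemann--Roch, a standard edge therefore satisfies
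\begin{equation}\label{eq:standard}
\hd{\cE}\hd{\cE'}=q^{-(g-1)s(r-s)}\,|\omega_z|.
\end{equation}

\subsection{Taut Paths}
A \emph{path} of length $\ell\geq0$ is a sequence of lattices $\cE_0\supseteq\dots\supseteq\cE_\ell$, up to simultaneous scaling, in which consecutive terms form edges. The $i$th edge gives maps $u_i:N_i\to N_{i-1}$ and $v_i:N_{i-1}\to N_i$, subsheaves $A_{i-1}\subseteq N_{i-1}$ and $B_i\subseteq N_i$, and an algebra $\cA_i$. The path is \emph{taut} if $A_i\cap B_i=0$ for $0<i<\ell$. It is \emph{split at $i$} if $N_i=A_i\oplus B_i$, and \emph{split} if this holds for all $0<i<\ell$.

\begin{lemma}\label{lem:taut}
Any ordered pair of vertices of $E$ is joined by a unique taut path. In a taut path:
\begin{enumerate}
\item $\cE_\ell\not\subseteq t\cE_0$, and $\cE_i=\cE_0\cap t^{i-\ell}\cE_\ell$ for all $i$;
\item the kernel of $N_i\to N_0$ is $B_i$ for $i>0$;
\item each $N_i$ embeds in $N_0\oplus N_\ell$.
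\end{enumerate}
\end{lemma}
\begin{proof}
In a taut path $u_i$ is injective on $A_i$, which is the image of $u_{i+1}$. This gives (2). In the same way, the kernel of $v_\ell\cdots v_{i+1}$ is $A_i$, and (3) follows. Hence $\cE_i\to\cE_0\oplus t^{i-\ell}\cE_\ell$ is injective modulo $t$, which gives the formula in (1). For $\ell>0$, the inequality $B_\ell\neq N_\ell$ shows that $\cE_\ell\not\subseteq t\cE_0$. The inequality $A_0\neq N_0$ shows that $\ell$ is minimal with $t^\ell\cE_0\subseteq\cE_\ell$. So the path is determined by its ends.

Conversely, represent two vertices by lattices $\cE'\subseteq\cE$ with $\cE'\not\subseteq t\cE$. Take $\ell$ minimal with $t^\ell\cE\subseteq\cE'$, and set $\cE_i=\cE\cap t^{i-\ell}\cE'$. Then $t\cE_{i-1}\subseteq\cE_i\subseteq\cE_{i-1}$, and our two normalizations make both inclusions strict. The identity $t\cE_{i-1}\cap\cE_{i+1}=t\cE_i$ says that the path is taut.
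\end{proof}

\subsection{The Stack of Paths}
Let $z$ be a taut path of length $\ell\geq1$, with edges $z_i$ and edge stacks $\cZ_i$. Then $z$ is an $\cO$-point of $\cZ_1\times_\cB\dots\times_\cB\cZ_\ell$.

\begin{prop}\label{prop:pathstack}
This fiber product is transversal along $z$. Its transversal locus is therefore a smooth model containing $z$, and
\begin{equation}\label{eq:product}
\frac{\hd{\cE_0}\hd{\cE_\ell}}{|\omega_z|}=\prod_{i=1}^\ell\frac{\hd{\cE_{i-1}}\hd{\cE_i}}{|\omega_{z_i}|}.
\end{equation}
\end{prop}
\begin{proof}
We must show that
\[
\bigoplus_{i=1}^\ell\cA_i\longrightarrow\bigoplus_{i=1}^{\ell-1}\End\cE_i,\qquad(a_i)\longmapsto(a_i-a_{i+1}),
\]
is surjective on $H^1$. It is enough to show that the cokernel has finite support. The map is surjective over $C$, so consider a generic point of $X$. Let $\pi$ be a uniformizer there, and let $m$ be the valuation of $t$. Choose a basis $(e_p)$ of the stalk of $\cE_0$ such that the $\pi^{\lambda_p}e_p$ form a basis of the stalk of $\cE_\ell$. By Lemma \ref{lem:taut}(1), the exponents of $\cE_i$ are
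\[
\lambda_p(i)=\max\{0,\ \lambda_p+m(i-\ell)\}.
\]
Each difference $\lambda_p(i)-\lambda_{p'}(i)$ is monotone in $i$. So, in each matrix entry, the fractional ideals defined by the $\End\cE_i$ form a monotone sequence. If it decreases, then $\cA_i=\End\cE_i$ in that entry, and we solve the equations starting from $a_\ell=0$. If it increases, we start from $a_1=0$ instead.

Transversality gives $|\omega_z|=\prod_{i=1}^\ell|\omega_{z_i}|\big/\prod_{i=1}^{\ell-1}|\omega_{\cE_i}|$, which is \eqref{eq:product}.
\end{proof}

For $\ell=0$ we use the model $\cB$. The diagram $(N_\bullet,u_\bullet,v_\bullet)$ depends only on $z$ modulo $t$. Hence, for each $a\geq1$, the taut paths of length $\ell$ form a disjoint union of residue classes of level $a$ in smooth models.

\section{Counting Paths and Square Integrability}\label{sec:count}
Call a lattice \emph{$c$-bounded} if its special fiber has $\mu_{\max}\leq c$. Put
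\[
m_\ell(c)=\int_M\sum_z\hd{\cE_0}\hd{\cE_\ell},
\]
where $z$ runs over the taut paths of length $\ell$ in $E$ whose two ends are $c$-bounded.

\begin{prop}\label{prop:count}
For each $c$ there is a constant $b$ such that
\[
m_\ell(c)\leq b\,(\ell+1)^b\,q^{-(g-1)\ell}\qquad\text{for all }\ell\geq0.
\]
\end{prop}
\begin{proof}
In this proof, ``bounded'' means bounded independently of $\ell$ and of the path.

\emph{The path is split at all but a bounded number of indices.} By Lemma \ref{lem:taut}(3), every $\cE_i$ is $c$-bounded. So the $N_i$ lie in a finite set, by Lemma \ref{lem:finite}(1). The numbers $\chi(A_i)$ and $\chi(B_{i+1})$ are bounded above and have constant sum, so both are bounded. By Lemma \ref{lem:finite}(2) there are finitely many possibilities for the subsheaves $A_i$ and $B_i$. The maps
\[
A_i\longrightarrow N_i/B_i\cong A_{i-1}
\]
are injective, and only finitely many Hilbert polynomials occur. So all but a bounded number of these maps are isomorphisms. The $i$th map is an isomorphism exactly when the path is split at $i$.

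Call the $i$th edge \emph{plain} if $1<i<\ell$ and the path is split at both $i-1$ and $i$. Plain edges are standard. Cut the path into its non-plain edges and its maximal runs of plain edges. The number of pieces is bounded, so the number of possible positions of the cuts is at most polynomial in $\ell$.

\emph{Each piece of a given length has a bounded number of possible reductions modulo $t$.} Consider first a single edge. Its local type and its residue class of level one are determined by the pair $(\cE/t^2\cE,A)$. Indeed, an isomorphism of such pairs lifts locally to an isomorphism of edges, and two lifts differ by a section of $1+t^2\End\cE\subseteq1+t\cA$. Only finitely many such pairs occur.

Now consider a run starting at the index $i$. Its edges are standard, so its reduction is determined by the diagram $(N_\bullet,u_\bullet,v_\bullet)$. Along the run, the maps $u$ identify the sheaves $A_\bullet$ and kill the $B_\bullet$, and the maps $v$ do the opposite. So the diagram is isomorphic to the constant diagram on $A_i\oplus B_i$, with $u$ and $v$ the two projections.

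The pieces are glued along isomorphisms of bundles from a finite set, so the number of gluings is bounded too. Thus our paths fill a number of residue classes of level one that is at most polynomial in $\ell$.

\emph{Each residue class has small mass.} By Lemma \ref{lem:mass}, a class has mass $v_1(z)\leq1$ for the density $|\omega_z|$. In \eqref{eq:product}, each plain edge contributes at most $q^{-(g-1)}$, by \eqref{eq:standard}. The remaining factors are bounded in number. By \eqref{eq:ratio} they take only finitely many values. The estimate follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
Let $f_c$ be the indicator function of the $c$-bounded lattices. By \eqref{eq:theta} and Lemma \ref{lem:taut},
\[
\int_M(\Theta f_c)^2=\sum_{\ell\geq0}m_\ell(c),
\]
which is finite because $g\geq2$. Every finitely supported $f\in V_n$ is dominated by a multiple of some $f_c$. By Lemma \ref{lem:exhaust}, the orbital integrals of all test sections converge absolutely outside a single null set and lie in $L^2(M)$. Hence $\iota$ descends to $\cS$, and $\iota\circ j=\Theta$.
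\end{proof}

\section{Fourier Analysis along a Path}\label{sec:fourier}

\subsection{Matched Higgs Fields}
Let $\cE,\cE'$ be any two lattices in $E$, and let $\cA=\End\cE\cap\End\cE'$. A Higgs field $\xi$ on $N$ or on $N'$ defines a map $\cA/t\cA\to K$ by $a\mapsto\tr(\xi a)$. We call this map the \emph{restriction} of $\xi$ to $\cA$. By Serre duality, it is determined by the functional that $\xi$ induces on $H^1(\cC,\cA)$.

Let $\gamma$ be a generic point of $X$, and trivialize $K$ at $\gamma$. The stalks of $\End\cE$ and $\End\cE'$ are self-dual for the trace form. So the dual of $\cA_\gamma$ is their sum, and for $\zeta$ in the generic stalk of $\End E$ we have
\begin{equation}\label{eq:dual}
\tr(\zeta\cA_\gamma)\subseteq t\cO_{\cC,\gamma}\iff\zeta\in(t\End\cE+t\End\cE')_\gamma.
\end{equation}

Given a taut path, say that Higgs fields $\xi$ on $N_0$ and $\xi'$ on $N_\ell$ are \emph{matched} if $\xi$ and $-\xi'$ have the same restriction to $\End\cE_0\cap\End\cE_\ell$. For $\ell=0$ this means that $\xi'=-\xi$.

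\begin{lemma}\label{lem:matched}
If $\ell\geq1$ and $\xi,\xi'$ are matched, then $B_\ell$ is $\xi'$-invariant. If moreover $\xi$ and $\xi'$ are both semistable, then $\mu(B_\ell)=\mu_0$.
\end{lemma}
\begin{proof}
Lift $\xi$ and $-\xi'$ to the stalks of $\End\cE_0$ and $\End\cE_\ell$ at $\gamma$. By \eqref{eq:dual}, the two lifts can be adjusted to coincide. So $N_\ell\to N_0$ intertwines $-\xi'$ with $\xi$ at every generic point, hence everywhere. Its kernel $B_\ell$ and its image $N_\ell/B_\ell$ are therefore invariant. In the semistable case both have slope at most $\mu_0=\mu(N_\ell)$, so both have slope $\mu_0$.
\end{proof}

\subsection{Stationary Phase}
\begin{prop}\label{prop:phase}
Let $f,h\in V_n$ and $\ell\geq0$. Let $w(z,\xi,\xi')$ be a function of a taut path $z$ of length $\ell$ and of Higgs fields $\xi$ on $N_0$ and $\xi'$ on $N_\ell$. Assume that $w$ depends only on the isomorphism class of $(N_\bullet,u_\bullet,v_\bullet,\xi,\xi')$, and that it vanishes on matched pairs. Then
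\[
\int_M\sum_z\sum_{\xi,\xi'}w(z,\xi,\xi')\,f(\cE_0,\xi)\,h(\cE_\ell,\xi')\,\hd{\cE_0}\hd{\cE_\ell}=0,
\]
provided that this expression converges absolutely.
\end{prop}
\begin{proof}
It suffices to treat one residue class of level $n-1$. Let $p_0,p_\ell$ be the two end maps from the ambient smooth model to $\cB$. By Lemma \ref{lem:mass} and \eqref{eq:ratio}, the contribution of the class is a constant times an integral over a ball of level $n-1$ centered at some $z$. The reduction modulo $t$ is constant on this ball. So we can treat each pair $(\xi,\xi')$ separately, and $w$ is constant. By \eqref{eq:fourier}, the integrand is a constant times
\[
\psi\big(\langle\xi,dp_0(y)\rangle+\langle\xi',dp_\ell(y)\rangle\big).
\]
The integral vanishes unless $\xi\circ dp_0+\xi'\circ dp_\ell=0$ on $\TT_z$.

The algebra $\cA=\End\cE_0\cap\End\cE_\ell$ preserves every $\cE_i$, by Lemma \ref{lem:taut}(1). So there is a map $H^1(\cC,\cA)\to\TT_z$ compatible with $dp_0$ and $dp_\ell$. The surviving pairs are therefore matched, and $w$ vanishes on them.
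\end{proof}

\subsection{Crossing an Edge}
The next proposition is the only place where we use that $h$ comes from a distribution on the stack over $F$.

\begin{prop}\label{prop:edge}
Let $h\in V_n$ represent $D\in\cS^*$, and let $(\cE,\cE')$ be an edge. Let $w$ be any function of a pair of Higgs fields, one on $A\cong N'/B$ and one on $N/A\cong B$. Then
\begin{multline*}
\hd{\cE}\sum_{\xi\text{ preserving }A}w(\xi_A,\xi_{N/A})\,h(\cE,\xi)\\
=\hd{\cE'}\sum_{\xi'\text{ preserving }B}w(\xi'_{N'/B},\xi'_B)\,h(\cE',\xi').
\end{multline*}
\end{prop}
\begin{proof}
Let $z$ be the given point of the edge stack $\cZ$, and put $a=n-1\geq2$. Let $\Lambda$ be the set of maps $\eta:\cA/t\cA\to K$ that vanish on $t\End\cE+t\End\cE'$. We regard its elements as functionals on $\TT_z=H^1(\cC,\cA)$. We claim that for $\eta\in\Lambda$,
\begin{equation}\label{eq:push}
\hd{z}\,\ball_a(z,\eta)=\hd{\cE}\sum_{\xi\text{ restricting to }\eta}\ball_a(\cE,\xi).
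\end{equation}

Choose a chart $T\to\cB$ at $\cE$, and then a chart $T'$ of $\cZ\times_\cB T$ at the resulting point. Then $T'$ is also a chart of $\cZ$ at $z$, and $T'_F\to T_F$ is smooth. Let $L:\cO^{m'}\to\cO^m$ be the linear part of $T'\to T$. By construction, $\cO^{m'}$ surjects onto $\cO^m\times_{\TT_\cE}\TT_z$. Since $t\End\cE\subseteq\cA$, the image of $L$ contains $t\cO^m$. Choose a linear map $L'$ with $LL'=t$. On the balls of level $a$, the map $T'\to T$ has the form
\[
y\longmapsto Ly+t^aQ(y)=L\big(y+t^{a-1}L'Q(y)\big),
\]
where $Q$ is given by convergent power series with coefficients in $\cO$. The inner map is an isometry of $\cO^{m'}$ congruent to the identity modulo $t$, so it preserves the measure $\psi(\eta(y))\,dy$. The direct image of this measure is therefore its direct image under $L$. By Fourier inversion, that is $\sum_\lambda\lambda(y)\,dy$, summed over the characters $\lambda$ of $\cO^m$ with $\lambda\circ L=\psi\circ\eta$.

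The surjectivity noted above shows that each such $\lambda$ factors through $\TT_\cE$. It is trivial on $t\TT_\cE$, because $\eta$ kills the image of $H^1(\cC,t\End\cE)$. So these characters are exactly the $\psi\circ\xi$ with $\xi$ restricting to $\eta$. Together with \eqref{eq:ratio}, this proves \eqref{eq:push}. The same argument applies to $\cE'$. Replacing $\eta$ by $-\eta$, applying $D$ and using \eqref{eq:hball}, we get
\begin{equation}\label{eq:fibers}
\hd{\cE}\sum_{\xi\mapsto\eta}h(\cE,\xi)=\hd{\cE'}\sum_{\xi'\mapsto\eta}h(\cE',\xi')\qquad(\eta\in\Lambda).
\end{equation}

A Higgs field $\xi$ on $N$ restricts to an element of $\Lambda$ if and only if its lifts at the generic points pair integrally with $\End\cE'$. This says that they preserve $\cE'$, that is, that $\xi$ preserves $A$. Likewise $\xi'$ restricts to an element of $\Lambda$ if and only if it preserves $B$. In both cases the lift at $\gamma$ lies in $\cA_\gamma$. By \eqref{eq:dual} it is determined by $\eta$ up to $t\End\cE+t\End\cE'$, which acts by zero on $\cE'/t\cE$ and on $\cE/\cE'$. These two sheaves are pure, so the Higgs fields induced on them depend only on $\eta$. Now multiply \eqref{eq:fibers} by the corresponding value of $w$ and sum over $\eta$.
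\end{proof}

\section{Vanishing and Inversion}\label{sec:proofs}

\subsection{Vanishing for Unstable Higgs Fields}
\begin{proof}[Proof of Theorem \ref{thm:vanishing}]
Suppose that $h\neq0$. Let $\theta$ be the smallest type of a Higgs field $\xi$ such that $h(\cE,\xi)\neq0$ for some $\cE$. By hypothesis $\theta$ is unstable. Put
\[
h_\theta(\cE)=\sum_{\xi\text{ of type }\theta}h(\cE,\xi),\qquad f=\overline{h_\theta}.
\]
The function $h_\theta\in V_n$ has a nonzero Fourier component, so it is nonzero. By Lemma \ref{lem:finite}, there is a $c$ such that every lattice admitting a Higgs field of type $\theta$ is $c$-bounded. The $c$-bounded lattices fall into finitely many classes in $Y_n$. On them, $h$ and the number of Higgs fields are bounded.

For an edge $e$, let $h_e$ be the common value of the two sides in Proposition \ref{prop:edge}, with $w$ the indicator function of the $\theta$-admissible pairs. For $\ell\geq1$ define
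\[
I_\ell=\int_M\sum_zf(\cE_0)\,\hd{\cE_0}\,h_{z_\ell},
\]
where $z$ runs over the split paths of length $\ell$ and $z_\ell$ is the last edge.

First compute $h_{z_\ell}$ at its initial vertex $\cE_{\ell-1}$. By Lemma \ref{lem:langton}(1), a Higgs field on $N_{\ell-1}$ contributes only if it has type $\theta$. It then contributes only to the edge defined by its maximal destabilizing subsheaf. Hence $I_\ell$ converges absolutely, and
\begin{equation}\label{eq:Ibound}
I_1=\int|h_\theta|^2>0,\qquad|I_\ell|\leq\mathrm{const}\cdot m_{\ell-1}(c).
\end{equation}
Let $\Xi(z)$ be the set of Higgs fields on $N_\ell$ of type $\theta$ whose maximal destabilizing subsheaf is a direct complement of $B_\ell$. The same computation gives
\begin{equation}\label{eq:Inext}
I_{\ell+1}=\int_M\sum_z\sum_{\xi'\in\Xi(z)}f(\cE_0)\,h(\cE_\ell,\xi')\,\hd{\cE_0}\hd{\cE_\ell},
\end{equation}
where $z$ still runs over the split paths of length $\ell$.

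Next compute $h_{z_\ell}$ at its final vertex $\cE_\ell$. The sum is over those $\xi'$ that preserve $B_\ell$ and make $(N_\ell/B_\ell,B_\ell)$ admissible. By Lemma \ref{lem:langton}(2) and the minimality of $\theta$, only those in $\Xi(z)$ contribute. Conversely, if $\xi'\in\Xi(z)$ preserves $B_\ell$, then this pair is admissible by Lemma \ref{lem:langton}(1). So $I_\ell$ is the part of \eqref{eq:Inext} in which $\xi'$ preserves $B_\ell$.

In the remaining part, expand $f(\cE_0)=\sum_\xi f(\cE_0,\xi)$. By Lemma \ref{lem:matched}, no pair $(\xi,\xi')$ occurring there is matched. So this part vanishes, by Proposition \ref{prop:phase}. Thus $I_\ell=I_{\ell+1}$ for all $\ell\geq1$. This contradicts \eqref{eq:Ibound}, because $m_\ell(c)\to0$ by Proposition \ref{prop:count}.
\end{proof}

Let $V_n^{ss}$ consist of the $f\in V_n$ such that $f(\cE,\xi)=0$ for all unstable $\xi$. By Lemma \ref{lem:finite}, these functions are supported on a fixed finite subset of $Y_n$. For $h\in V_n$, let $h^{ss}\in V_n^{ss}$ be the sum of its semistable components. Proposition \ref{prop:phase} with $\ell=0$ gives
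\begin{equation}\label{eq:orth}
\int fh=\int fh^{ss}\qquad(f\in V_n^{ss}).
\end{equation}

\begin{corollary}\label{cor:span}
We have $\cS_n=j(V_n^{ss})$. In particular, $\cS_n$ is finite-dimensional.
\end{corollary}
\begin{proof}
Suppose that $D\in\cS^*$ kills $j(V_n^{ss})$, and let $h$ represent $D$. Taking $f=\overline{h^{ss}}$ in \eqref{eq:orth} gives $h^{ss}=0$. Then $h=0$ by Theorem \ref{thm:vanishing}, so $D$ kills $\cS_n$.
\end{proof}

\subsection{The Alternating Sum over Simplices}
A \emph{simplex} $\tau$ of $E$ is a nonempty set of vertices whose lattices, taken all together, are totally ordered by inclusion. Choose a lattice $\cE$ representing one of its vertices. Then $\tau$ is the same as a flag
\[
0\subsetneq A^1\subsetneq\dots\subsetneq A^m\subsetneq N
\]
of saturated subsheaves, where $m+1$ is the number of vertices. We write $m=\dim\tau$.

Let $h$ represent $D$, and put
\[
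h_\tau=\hd{\cE}\sum_\xi h(\cE,\xi),
\]
summed over those $\xi$ that preserve the flag and make all its successive quotients semistable of slope $\mu_0$. Equivalently, $\xi$ is semistable and each $A^i$ is invariant of slope $\mu_0$. Passing to another vertex of $\tau$ crosses the edge defined by some $A^i$, and permutes the successive quotients cyclically. By Proposition \ref{prop:edge}, $h_\tau$ is therefore independent of the chosen vertex. Sharing $h_\tau$ equally among the vertices of $\tau$ gives
\begin{equation}\label{eq:simplices}
\Theta(h^\sharp)=\sum_\tau(-1)^{\dim\tau}h_\tau.
\end{equation}
By Lemma \ref{lem:finite}, there is a $c$ such that only $c$-bounded vertices occur here, each with a bounded number of flags and Higgs fields. So $\sum_\tau|h_\tau|$ is at most a constant times $\Theta f_c$, which lies in $L^2(M)$. This justifies \eqref{eq:simplices} and the rearrangements below.

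\begin{proof}[Proof of Theorem \ref{thm:inversion}]
By Corollary \ref{cor:span} we may write $\varphi=j(f)$ with $f\in V_n^{ss}$. We must show that
\begin{equation}\label{eq:goal}
\int_M\sum_{\cE_0}f(\cE_0)\,\hd{\cE_0}\sum_\tau(-1)^{\dim\tau}h_\tau=\int fh,
\end{equation}
where $\cE_0$ runs over the vertices of $E$.

Fix $\cE_0$. Every vertex has a unique representative that is contained in $\cE_0$ but not in $t\cE_0$. Assign to a simplex $\tau$ the vertex whose representative is smallest, and compute $h_\tau$ there. By Lemma \ref{lem:taut}, this representative is the end $\cE_\ell$ of a unique taut path from $\cE_0$. The simplices assigned to it are given by the chains
\[
\cE_\ell\subsetneq\cE^1\subsetneq\dots\subsetneq\cE^m\subseteq\cE_0\cap t^{-1}\cE_\ell.
\]
Put $A^i=t\cE^i/t\cE_\ell$. By Lemma \ref{lem:taut}(2), these chains correspond to the flags of saturated subsheaves
\[
0\subsetneq A^1\subsetneq\dots\subsetneq A^m\subseteq B_\ell,
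\]
where we set $B_0=0$. So the left side of \eqref{eq:goal} is the sum, over $\ell\geq0$, of expressions of the form in Proposition \ref{prop:phase}. The weight $w(z,\xi,\xi')$ is zero unless $\xi$ and $\xi'$ are both semistable. In that case it is $\sum(-1)^m$, summed over the flags in $B_\ell$ whose members are $\xi'$-invariant of slope $\mu_0$.

Suppose that $\ell\geq1$ and that $\xi,\xi'$ are semistable and matched. By Lemma \ref{lem:matched}, the nonzero sheaf $B_\ell$ is itself invariant of slope $\mu_0$. Adding or removing $B_\ell$ at the top of a flag is then a sign-reversing involution, so $w=0$. By Proposition \ref{prop:phase}, all terms with $\ell\geq1$ vanish. For $\ell=0$ only the empty flag occurs, and the term is $\int fh^{ss}$. This equals $\int fh$, by \eqref{eq:orth}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
Suppose that $\iota(\varphi)=0$. By Lemma \ref{lem:exhaust}, $\varphi\in\cS_n$ for some $n\geq3$. Theorem \ref{thm:inversion} gives $D(\varphi)=0$ for every linear functional $D$ on $\cS$. Hence $\varphi=0$.
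\end{proof}

\section{Applications: Hecke Operators and Projective Bundles}\label{sec:applications}

\subsection{Hecke Operators}
We recall the definition; compare \cite[\S5]{BK} and \cite[\S5]{BKPW}. For $x\in C(F)$ and $0\leq i\leq r$, let $\cH$ be the stack of inclusions $E'\subseteq E$ whose quotient $Q$ is a bundle of rank $i$ on the point $x$. The maps $p$ and $p'$ that record $E$ and $E'$ are Grassmann bundles. If $W$ is the kernel of $E_x\to Q$, their relative tangent bundles are $\Hom(W,Q)$ and $\Hom(Q,W)\otimes T_xC$. A generator of $T_xC$ thus trivializes $\omega_p\otimes\omega_{p'}$, and gives an isomorphism
\begin{equation}\label{eq:heckeiso}
p^*|\omega|^{1/2}\cong p'^*|\omega|^{1/2}\otimes|\omega_{p'}|.
\end{equation}
The Hecke operator is $H_x^i=p'_*p^*$. The same formula defines it on half-densities on $M$, and it commutes with $\iota$ by Tonelli's theorem.

\begin{proof}[Proof of Corollary \ref{cor:hecke}]
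By Theorem \ref{thm:main} we may regard $\cS^{\mathrm{per}}$ as a subspace of the Hilbert space. It is dense, since it contains the locally constant half-densities with compact support on the stable locus. It is the increasing union of the finite-dimensional spaces $\cS_n^{\mathrm{per}}$.

Since $\cC$ is regular, $x$ extends to a section through its smooth locus. So $\cH$ and \eqref{eq:heckeiso} are defined over $\cO$, for a suitable generator of $T_xC$. The maps $p$ and $p'$ are proper. Hence, for given $E'\subseteq E$, lattices in $E$ and lattices in $E'$ correspond bijectively through $\cH(\cO)$. It follows that $H_x^i(\Theta f)=\Theta f'$, where
\[
f'(\cE')=\int_{p'^{-1}(\cE')(\cO)}f(\cE)
\]
is the integral for the Weil measure on the Grassmannian. If $f\in V_n$ has finite support, then so does $f'$, and $f'(\cE')$ depends only on $\cE'$ and $x$ modulo $t^n$. So $H_x^i$ preserves $\cS_n^{\mathrm{per}}$, and its action there depends only on $x$ modulo $t^n$.

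Operators at distinct points commute, since both products are given by the correspondence that modifies a bundle at the two points. Replacing $x$ by a nearby point shows that operators at the same point commute as well. By Fubini's theorem, the adjoint of $H_x^i$ is given by the transposed correspondence, so it equals $(H_x^r)^{-1}H_x^{r-i}$. The $H_x^i$ are thus commuting normal operators on each $\cS_n^{\mathrm{per}}$. Diagonalize them on $\cS_3^{\mathrm{per}}$ and on the orthogonal complement of each $\cS_n^{\mathrm{per}}$ in $\cS_{n+1}^{\mathrm{per}}$.
\end{proof}

\subsection{Projective Bundles}
Consider the Schwartz space of half-densities on the stack of $\PGL_r$-bundles on $C$. Let $\cS^{\mathrm{lift}}$ be the subspace spanned by the test sections supported on the open set of bundles $\mathbb{P}(E)$, with $E$ a vector bundle on $C$.

\begin{corollary}\label{cor:pgl}
An element of $\cS^{\mathrm{lift}}$ whose orbital integrals vanish almost everywhere is zero.
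\end{corollary}
\begin{proof}
The morphism $E\mapsto\mathbb{P}(E)$ is smooth, and its relative canonical bundle is constant. Integration along it maps the sum of the Schwartz spaces of all degrees onto $\cS^{\mathrm{lift}}$, and it is invariant under $\Pic(C)$. The subgroup $\Pic^0(C)$ is compact and acts with open stabilizers. So any element of $\cS^{\mathrm{lift}}$ is the image of a sum $\sum_d\varphi_d$ of $\Pic^0(C)$-invariant vectors, where $d$ runs over representatives of the degrees modulo $r\deg\Pic(C)$.

Let $E$ be a general stable bundle of one of these degrees $d$. By Fubini's theorem, the orbital integral of the image at $\mathbb{P}(E)$ is a positive multiple of the integral of $\iota(\varphi_d)(E\otimes L)$ over $L\in\Pic^0(C)$. This in turn is a positive multiple of $\iota(\varphi_d)(E)$. So the hypothesis gives $\iota(\varphi_d)=0$ for each $d$, and Theorem \ref{thm:main} gives $\varphi_d=0$.
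\end{proof}

\end{document}
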